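\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\K}{\mathrm{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\bott}{\operatorname{bott}}

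\title{BOTT CLASSES AND THE FAILURE OF $C^*$-SUPERRIGIDITY FOR TORSION-FREE NILPOTENT GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be the group of rational points of the four-dimensional Engel group. We show that two non-conjugate elements $b$ and $zb$ of $E$, with $z$ central, are approximately unitarily equivalent in $C^*(E)$. For this we solve the rotation relation $wb=zbw$ approximately in every fibre of $C^*(E)$ over the dual of the centre, with a prescribed Bott class, and we glue the solutions. As an application, we construct $2^{\aleph_0}$ pairwise non-isomorphic countable torsion-free nilpotent groups of class $4$ whose group $C^*$-algebras are all isomorphic. This gives a negative answer to the question whether every torsion-free group is $C^*$-superrigid, already for amenable groups.
\end{abstract}

\section{Introduction}

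The reduced $C^*$-algebra $C^*_r(G)$ of a discrete group $G$ is the norm closure of the complex group ring in the left regular representation. When $G$ is amenable, it coincides with the full group $C^*$-algebra $C^*(G)$. The group $G$ is called \emph{$C^*$-superrigid} if $C^*_r(G)\cong C^*_r(H)$ implies $G\cong H$ for every group $H$. This property fails easily in the presence of torsion, since all abelian groups of order $n$ have the $C^*$-algebra $\C^n$.

For torsion-free groups the evidence has pointed the other way. Torsion-free abelian groups are $C^*$-superrigid by a theorem of Scheinberg (\cite{Scheinberg}). Chifan and Ioana (\cite{CI}) found non-amenable $C^*$-superrigid groups among amalgamated free products. Using the $\K$-theory of noncommutative tori, Eckhardt and Raum proved the following:

\begin{theorem}[\cite{ER}]\label{thm:ER}
Every finitely generated torsion-free $2$-step nilpotent group is $C^*$-superrigid.
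\end{theorem}

For a finitely generated torsion-free nilpotent group of any class, they also recovered the class and the subquotients of the upper central series from the $C^*$-algebra. Omland (\cite{Omland}) showed that free nilpotent groups are $C^*$-superrigid. These results bear on the following question, which is a $C^*$-algebraic form of the isomorphism problem for group rings (see the introduction of \cite{ER}, and \cite{STW} for the amenable case):
\begin{center}
\emph{Is every countable torsion-free group $C^*$-superrigid?}
\end{center}
We are not aware of an earlier counterexample. In this paper we show that the answer is negative even for nilpotent groups.

\begin{theorem}[cf.\ Theorem~\ref{thm:main}]\label{thm:intro1}
There is a family of $2^{\aleph_0}$ pairwise non-isomorphic countable torsion-free nilpotent groups of class $4$ whose group $C^*$-algebras are all isomorphic. The isomorphisms can be chosen to preserve the canonical traces.
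\end{theorem}

Our method comes from the stability of rotation relations. Exel and Loring (\cite{EL}) attached to a pair of almost commuting unitaries a class in $\K_0$, the Bott element. For unitaries which almost satisfy $vu=e^{2\pi i\theta}uv$, the same role is played by a class modelled on the Rieffel projection (\cite{HL,HW}). Chakraborty and Hua (\cite{CH}) extended these Bott classes to $n$ unitaries. They used the classes to prescribe the $\K$-theory of a homomorphism from a noncommutative torus, realized this homomorphism by Lin's existence theorem, and moved it close to the given unitaries by Lin's uniqueness theorem.

We apply this idea, for two unitaries, to a rotation relation whose angle is a \emph{central element of a group}. The rational Engel group $E$ contains elements $b,y,s$ and a central element $z$ with $ys=zsy$, while no $g\in E$ satisfies $gb=zbg$. We transfer the rotation relation from the pair $(y,s)$ to a pair $(w,b)$, where $w$ is a unitary of $C^*(E)$, keeping the Bott class fixed.

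\begin{theorem}[cf.\ Theorem~\ref{thm:conj}]\label{thm:intro2}
For any $\ep>0$ there exists a unitary $w\in C^*(E)$ such that
$$\|wbw^*-zb\|<\ep .$$
\end{theorem}

All fibres of $C^*(E)$ over the dual of the centre are simple, except one. In the simple fibres we follow the strategy of \cite{CH}. The main point is the exceptional fibre. There $z=1$, but the obvious solution $w=1$ does not have the required Bott class, and we construct another one. The local solutions are then glued with the Basic Homotopy Lemma of Bratteli, Elliott, Evans and Kishimoto (\cite{BEEK}), a standard way of using that lemma. To pass from Theorem~\ref{thm:intro2} to Theorem~\ref{thm:intro1} we use the classical fact that a summable perturbation of a product type action is a cocycle perturbation. Our groups are not finitely generated, and we do not decide the question for finitely generated groups.

The paper has three further sections. Section~\ref{sec:pre} fixes notation and states the results that we quote. In Section~\ref{sec:bott} we define the Bott classes and prove Theorem~\ref{thm:intro2}. In Section~\ref{sec:groups} we construct the groups and prove Theorem~\ref{thm:intro1}. The Appendix compares our Bott classes with those of Exel and Loring.

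\section{Preliminaries}\label{sec:pre}

\begin{notation}
For group elements or unitaries we write $[v,u]=vuv^{-1}u^{-1}$ and $\Ad v(a)=vav^{-1}$. A bracket with one entry denotes a class in $\K$-theory. For a unital $C^*$-algebra $\cD$, we let $U_k(\cD)$ be the unitary group of $M_k(\cD)$, and we identify $\pi_1(U_\infty(\cD))$ with $\K_0(\cD)$ by Bott periodicity. If $\|vu-uv\|$ is smaller than a universal constant, $\bott(u,v)\in\K_0(\cD)$ is the Bott element of \cite{EL}; the definition is recalled in \cite[Section 2]{CH}. Given a tracial state $\tau$, a unitary $u$ is a \emph{Haar unitary} if $\tau(u^n)=0$ for all $n\neq0$. Its spectrum is then $\T$.
\end{notation}

\begin{definition}
For $\theta\in[0,1)$, the \emph{rotation algebra} $\cA_\theta$ is the universal $C^*$-algebra generated by unitaries $\fu,\fv$ with $[\fv,\fu]=e^{2\pi i\theta}$. Its canonical tracial state $\tau_\theta$ vanishes on $\fv^j\fu^k$ for $(j,k)\neq(0,0)$.
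\end{definition}

The trace $\tau_\theta$ is faithful, $\K_0(\cA_\theta)\cong\Z^2$, and $\K_1(\cA_\theta)$ is free with basis $[\fu],[\fv]$. For $\theta\neq0$ the Rieffel projection in $\cA_\theta$ has trace $\theta$ (\cite{Rieffel}). Every $\cA_\theta$ is an AH-algebra. For rational $\theta$ it is the endomorphism algebra of a vector bundle over $\T^2$, and for irrational $\theta$ it is a simple AT-algebra of real rank zero (\cite{EE}).

\begin{definition}
Denote by $\cS$ the class of unital simple separable infinite dimensional $C^*$-algebras which have tracial rank zero and a unique tracial state.
\end{definition}

The class $\cS$ contains the irrational rotation algebras and is closed under taking non-zero corners. An algebra $\cD\in\cS$ has real rank zero and stable rank one, and an element of $\K_0(\cD)$ with positive trace is positive (see \cite{Lin-book}). In particular, two unitaries of $\cD$ with the same $\K_1$-class are homotopic.

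We need the following cases of Lin's existence and uniqueness theorems.

\begin{theorem}[\cite{Lin09}, \cite{Lin07}]\label{thm:Lin}
Let $\cD\in\cS$, with tracial state $\tau$.

{\rm(1)} Let $(\cC,\tau_{\cC})$ be $C(\T)$ with the Lebesgue trace, or $(\cA_\theta,\tau_\theta)$. Let $\kappa_i:\K_i(\cC)\to\K_i(\cD)$, $i=0,1$, be homomorphisms with $\kappa_0([1])=[1]$ and $\tau_*\circ\kappa_0=(\tau_{\cC})_*$. Then there is a unital monomorphism $\varphi:\cC\to\cD$ which induces $\kappa_0,\kappa_1$ and satisfies $\tau\circ\varphi=\tau_{\cC}$.

{\rm(2)} Two Haar unitaries of $\cD$ with the same class in $\K_1(\cD)$ are approximately unitarily equivalent.
\end{theorem}

The cited theorems are stated for all unital AH-algebras $\cC$, in terms of $\mathrm{KL}(\cC,\cD)$. Here $\K_*(\cC)$ is free, so a $\mathrm{KL}$-class is just a pair $(\kappa_0,\kappa_1)$. The strict positivity of $\kappa_0$ required in \cite{Lin09} holds because $\tau_{\cC}$ is faithful. By (1), every class in $\K_1(\cD)$ contains a Haar unitary.

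\begin{theorem}[Basic Homotopy Lemma, \cite{BEEK}; see also \cite{Lin10}]\label{thm:BHL}
For any $\ep>0$ there exists $\delta>0$ with the following property. Let $\cD$ be a unital simple $C^*$-algebra of real rank zero and stable rank one. Let $u,v\in\cD$ be unitaries such that $u$ has spectrum $\T$ and
$$\|uv-vu\|<\delta,\qquad [v]=0,\qquad \bott(u,v)=0 .$$
Then there is a continuous path of unitaries $v_t$ from $1$ to $v$ with $\|uv_t-v_tu\|<\ep$ for all $t$.
\end{theorem}

\begin{proposition}\label{prop:reg}
Let $\Gamma$ be a countable nilpotent group whose finitely generated subgroups have Hirsch length at most $h$. Let $\cD$ be a simple infinite dimensional quotient of $C^*(\Gamma)$ with a unique tracial state $\tau$. If $\tau_*(\K_0(\cD))$ is dense in $\R$, then $\cD\in\cS$.
\end{proposition}

\begin{proof}
By \cite{EGM}, the $C^*$-algebra of each finitely generated subgroup of $\Gamma$ has decomposition rank at most $2\cdot h!-1$. This bound passes to inductive limits and quotients (\cite{KW}), hence to $\cD$. A unital simple separable infinite dimensional $C^*$-algebra of finite decomposition rank is $\mathcal Z$-stable (\cite{W10}). A unital simple exact finite $\mathcal Z$-stable $C^*$-algebra has real rank zero if the image of $\K_0$ is dense in the continuous affine functions on its tracial states (\cite{Rordam}). Finally, a unital simple separable $\mathcal Z$-stable $C^*$-algebra of real rank zero and finite decomposition rank has tracial rank zero (\cite{W07}).
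\end{proof}

\begin{definition}
Let $X$ be a compact metric space. A unital \emph{$C(X)$-algebra} is a unital $C^*$-algebra $\cA$ with a unital homomorphism from $C(X)$ to its centre. For a closed set $Y\subset X$ put $\cA|_Y=\cA/C_0(X\setminus Y)\cA$. The \emph{fibre} at $x$ is $\cA|_x=\cA|_{\{x\}}$, and $a(x)$ is the image of $a$ in it.
\end{definition}

We use three standard facts (see \cite[Section 2]{Dadarlat}). First, $\|a\|=\max_x\|a(x)\|$. Second, $\cA|_{Y\cup Y'}$ is the pullback of $\cA|_Y$ and $\cA|_{Y'}$ over $\cA|_{Y\cap Y'}$. Third, $\cA|_x$ is the inductive limit of the algebras $\cA|_N$, where $N$ runs over the closed neighbourhoods of $x$.

\begin{lemma}\label{lem:lift}
Let $\cA$ be a unital $C(X)$-algebra and let $x\in X$. Each of the following holds once the closed neighbourhood $N$ of $x$ is made small enough.

{\rm(1)} A given unitary of $\cA|_x$, or a given unital copy of $M_2\oplus\C$ in $\cA|_x$, lifts to $\cA|_N$. So does a given unitary in the corner cut out by a lifted projection.

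{\rm(2)} A strict upper bound for the norm of an element, or an equality of two $\K$-theory classes, holds over $N$ if it holds at $x$. A norm bound which holds at $x$ along a continuous path holds over $N$ along that path.

{\rm(3)} If $v,v'$ are unitaries defined near $x$, then a given path of unitaries from $v(x)$ to $v'(x)$ lifts to a path of unitaries from $v$ to $v'$ in $\cA|_N$.
\end{lemma}

\begin{proof}
Parts (1) and (2) are standard properties of inductive limits, together with compactness of $[0,1]$. For (3), lift the path to a path of unitaries $\gamma$ starting at $v$. The unitary $\gamma(1)^*v'$ equals $1$ at $x$. Over a small $N$ it is therefore $e^{ih}$, with $h$ self-adjoint and $h(x)=0$. Then $t\mapsto\gamma(t)e^{ith}$ is the required lift.
\end{proof}

\section{Bott classes and construction of approximate conjugacies}\label{sec:bott}

The angle in our rotation relation will run over the whole circle, including the point $1$. We therefore describe Bott classes by loops of unitaries, which treats all angles at once.

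\begin{definition}
Let $\cD$ be a unital $C^*$-algebra. A continuous path $\gamma:[0,1]\to U_2(\cD)$ is \emph{nearly closed} if $\gamma(0)=1$ and $\|\gamma(1)-1\|<2$. In this case we denote by $\langle\gamma\rangle\in\K_0(\cD)$ the class of the loop
$$t\mapsto\gamma(t)\exp(-t\log\gamma(1)).$$
\end{definition}

The class $\langle\gamma\rangle$ is natural for unital homomorphisms. It is invariant under homotopies through nearly closed paths.

\begin{lemma}\label{lem:paths}
Let $\gamma,\gamma'$ be nearly closed paths.

{\rm(1)} $\langle\gamma^*\rangle=-\langle\gamma\rangle$.

{\rm(2)} If $\|\gamma(1)-1\|<1$ and $\|\gamma'(1)-1\|<1$, then the pointwise product satisfies $\langle\gamma\gamma'\rangle=\langle\gamma\rangle+\langle\gamma'\rangle$.

{\rm(3)} $\langle\nu\gamma\nu^*\rangle=\langle\gamma\rangle$ for every continuous path $\nu$ in $U_2(\cD)$.
\end{lemma}

\begin{proof}
The paths $\gamma_\sigma(t)=\gamma(t)\exp(-\sigma t\log\gamma(1))$, $\sigma\in[0,1]$, deform $\gamma$ to a loop without increasing the distance from the endpoint to $1$. This reduces (1) and (2) to loops, where they are well known. For (3), deform $\nu$ to the constant path $\nu(0)$, and use that inner automorphisms act trivially on $\K_0$.
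\end{proof}

\begin{definition}
Let $R_t\in M_2(\C)$ be the rotation through the angle $\pi t/2$. For unitaries $v,u\in\cD$ put
$$\hat v(t)=R_t(1\oplus v)R_t^*,\qquad \omega(v,u)(t)=[\hat v(t),\,u\oplus1],\qquad t\in[0,1].$$
Since $\hat v(0)=1\oplus v$ and $\hat v(1)=v\oplus1$, the path $\omega(v,u)$ runs from $1$ to $[v,u]\oplus1$.
\end{definition}

The path $\omega(v,u)$ is constant if $v=1$ or $u=1$. The map $v\mapsto\hat v$ is multiplicative, and so
\begin{equation}\label{eq:mult}
\omega(wv,u)\,\omega(w,u)^*=\hat w\,\omega(v,u)\,\hat w^* .
\end{equation}
The next lemma is known in various forms. We include a proof in the Appendix.

\begin{lemma}\label{lem:compare}
There are $\delta_0>0$ and a sign such that $\langle\omega(v,u)\rangle=\pm\bott(u,v)$ for all unitaries $u,v$ with $\|uv-vu\|<\delta_0$ in any unital $C^*$-algebra.
\end{lemma}

We now introduce the group. Let $V$ be the additive group of symmetric $2\times2$ matrices over $\Q$. Let $a\in\Q$ act on $V$ by
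$$M\mapsto P_aMP_a^t,\qquad P_a=\begin{pmatrix}1&-a\\0&1\end{pmatrix}.$$

\begin{definition}
The \emph{rational Engel group} is $E=V\rtimes\Q$. We write it multiplicatively, with $s^a$ for the element $a$ of the acting group, and for $q\in\Q$ we put
$$b^q=\begin{pmatrix}0&0\\0&q\end{pmatrix},\qquad y^q=\begin{pmatrix}0&q\\q&0\end{pmatrix},\qquad z^q=\begin{pmatrix}2q&0\\0&0\end{pmatrix}.$$
\end{definition}

A direct computation gives
\begin{equation}\label{eq:rel}
s^ab^qs^{-a}=b^qy^{-aq}z^{a^2q/2},\qquad [y^q,s^a]=z^{aq}.
\end{equation}
Thus $E$ is torsion-free and nilpotent of class $3$, with centre $Z=\{z^q:q\in\Q\}$, and its finitely generated subgroups have Hirsch length at most $4$. The elements $b$ and $zb$ are not conjugate in $E$, because conjugation preserves the determinant on $V$.

For the rest of this section let $\cA=C^*(E)$. Let $X$ be the Pontryagin dual of $\Q\cong Z$, and let $x_0\in X$ be the trivial character. Then $\cA$ is a $C(X)$-algebra, and $z^q$ becomes the scalar $x(q)$ in $\cA|_x$. The fibre $\cA|_x$ is a twisted group $C^*$-algebra of $E/Z$ (\cite{PR}), and $\cA|_{x_0}=C^*(E/Z)$. We use the same letter for an element of $E$ and for its images in quotients of $\cA$.

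\begin{lemma}\label{lem:fibres}
If $x\neq x_0$, then $\cA|_x\in\cS$, and its tracial state vanishes on $E\setminus Z$.
\end{lemma}

\begin{proof}
Let $\tau$ be a tracial state on $\cA|_x$, and let $g\in E\setminus Z$. There are three cases.

If $g=Ms^a$ with $M\in V$ and $a\neq0$, then $y^qgy^{-q}=x(aq)g$ for all $q\in\Q$. Since $x\neq x_0$, this gives $\tau(g)=0$.

If $g=y^qz^{q'}$ with $q\neq0$, then $s^ags^{-a}=x(-aq)g$ for all $a\in\Q$, and again $\tau(g)=0$.

If $g\in V$ has a non-zero lower right entry, put $g_a=s^ags^{-a}$. By (\ref{eq:rel}) and the second case, $\tau(g_{a'}^*g_a)=0$ for $a\neq a'$. So the $g_a$ form an infinite orthonormal set in $L^2(\tau)$. They all have trace $\tau(g)$, and Bessel's inequality gives $\tau(g)=0$.

Hence the canonical trace $\tau$ of the twisted group algebra is the only tracial state. It is faithful because $E/Z$ is amenable. Every non-zero quotient of $\cA|_x$ has a tracial state, obtained by averaging a state over $\Ad E$ with an invariant mean. So $\tau$ vanishes on every proper closed ideal, and $\cA|_x$ is simple. It is infinite dimensional since $b$ is a Haar unitary.

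The group $x(\Q)$ is a non-trivial divisible subgroup of $\T$, so it is dense. If $x(q)=e^{2\pi i\theta}$ with $0<\theta<1$, then $\fv\mapsto y^q$, $\fu\mapsto s$ defines a trace preserving homomorphism $\cA_\theta\to\cA|_x$. The image of the Rieffel projection has trace $\theta$. Hence $\tau_*(\K_0(\cA|_x))$ is dense in $\R$, and Proposition~\ref{prop:reg} applies.
\end{proof}

\begin{definition}\label{def:sol}
Let $\cD$ be a quotient of $\cA$ and let $0<\delta<1/2$. A unitary $w\in\cD$ is a \emph{$\delta$-solution} if
$$\|[w,b]-z\|=\|wbw^*-zb\|<\delta .$$
Since $[y,s]=z$, the path $\omega(w,b)\,\omega(y,s)^*$ then ends within $\delta$ of $1$. The \emph{Bott class} of $w$ is
$$\beta(w)=\langle\omega(w,b)\,\omega(y,s)^*\rangle\in\K_0(\cD).$$
We call $w$ \emph{admissible} if $[w]=0$ in $\K_1(\cD)$ and $\beta(w)=0$ in $\K_0(\cD)$.
\end{definition}

Admissible $\delta$-solutions pass to quotients. By Lemma~\ref{lem:lift} they also extend from a fibre to a closed neighbourhood.

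\begin{lemma}\label{lem:diff}
Let $w,w'\in\cD$ be $\delta$-solutions and let $v=w^*w'$. Then $\|vb-bv\|<2\delta$ and
$$\beta(w')-\beta(w)=\langle\omega(v,b)\rangle .$$
\end{lemma}

\begin{proof}
We have $\|vbv^*-b\|=\|w'bw'^*-wbw^*\|<2\delta$. By (\ref{eq:mult}),
$$\omega(w',b)\,\omega(y,s)^*=\big(\hat w\,\omega(v,b)\,\hat w^*\big)\big(\omega(w,b)\,\omega(y,s)^*\big).$$
Both factors end at distance less than $1$ from $1$. Now apply Lemma~\ref{lem:paths}.
\end{proof}

The plan is as follows. We first find an admissible solution in every fibre. By Lemma~\ref{lem:diff} and Theorem~\ref{thm:BHL}, two admissible solutions in a simple fibre can be joined by a path of solutions. Since $X$ is one-dimensional, these paths are enough for gluing, and we can arrange that no gluing takes place at $x_0$. We begin with the simple fibres.

\begin{proposition}\label{prop:simple}
Let $x\neq x_0$ and $0<\delta<1/2$. Then $\cA|_x$ contains an admissible $\delta$-solution.
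\end{proposition}

\begin{proof}
Write $x(1)=e^{2\pi i\theta}$ with $\theta\in[0,1)$. By (\ref{eq:rel}) and Lemma~\ref{lem:fibres}, there is a trace preserving unital homomorphism
$$\varphi_0:\cA_\theta\to\cA|_x,\qquad \varphi_0(\fv)=y,\quad\varphi_0(\fu)=s .$$
By Theorem~\ref{thm:Lin}(1), there is a trace preserving unital homomorphism $\varphi_1:\cA_\theta\to\cA|_x$ which induces the same map on $\K_0$ as $\varphi_0$ and satisfies
$$[\varphi_1(\fv)]=0,\qquad[\varphi_1(\fu)]=[b].$$
Both $u:=\varphi_1(\fu)$ and $b$ are Haar unitaries. By Theorem~\ref{thm:Lin}(2), after composing $\varphi_1$ with an inner automorphism we may assume that $\|u-b\|<\delta/2$.

Put $w=\varphi_1(\fv)$. Then $[w]=0$ and $[w,u]=e^{2\pi i\theta}=z$. Join $u$ to $b$ by a path of unitaries $u_\sigma$ with $\|u_\sigma-u\|<\delta/2$. Then $\|[w,u_\sigma]-z\|<\delta$ for all $\sigma$. So $w$ is a $\delta$-solution, and
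$$\beta(w)=\langle\omega(w,u)\,\omega(y,s)^*\rangle .$$
Let $d(t)=e^{2\pi i\theta t}\oplus1$. Then $\omega(\fv,\fu)d^*$ is a loop in $U_2(\cA_\theta)$. Let $\ell_\theta\in\K_0(\cA_\theta)$ be its class. Since
$$\omega(w,u)\,\omega(y,s)^*=\big(\omega(w,u)d^*\big)\big(\omega(y,s)d^*\big)^*,$$
we obtain $\beta(w)=(\varphi_1)_*(\ell_\theta)-(\varphi_0)_*(\ell_\theta)=0$.
\end{proof}

\begin{remark}
The path $\omega(\fv,\fu)$ consists of commutators, so $\ell_\theta$ has trace $-\theta$. For irrational $\theta$ the trace is injective on $\K_0(\cA_\theta)$, and $-\ell_\theta$ is the class of the Rieffel projection. Thus the condition $\beta(w)=0$ asks $(w,b)$ and $(y,s)$ to have the same Rieffel class, in the spirit of \cite{HW,CH}. We will not need this identification.
\end{remark}

Next we treat the exceptional fibre. There $y$ is central, and we need a unitary $w$ which almost commutes with $b$ and has the same Bott element with $b$ as $y$ has with $s$. We find it by splitting off from $b$, over a short arc in the spectrum of $y$, a summand with the $\K_1$-class of $s$.

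\begin{proposition}\label{prop:exc}
Let $0<\delta<1/2$. Then $\cA|_{x_0}$ contains an admissible $\delta$-solution.
\end{proposition}

\begin{proof}
Let $H$ be the subgroup of $E/Z$ generated by $b$ and $s$. By (\ref{eq:rel}) it is the discrete Heisenberg group, with centre generated by $y$. Put $\cC=C^*(H)\subset\cA|_{x_0}$. Since $z=1$ in $\cA|_{x_0}$, the path $\omega(y,s)$ is a loop. By Lemma~\ref{lem:paths} it suffices to find a unitary $w\in\cC$ with
\begin{equation}\label{eq:goal}
\|[w,b]-1\|<\delta,\qquad [w]=0,\qquad\langle\omega(w,b)\rangle=\langle\omega(y,s)\rangle\ \text{ in }\K_0(\cC).
\end{equation}

\emph{Step 1: splitting $b$ in one fibre.} Regard $\cC$ as a $C(\T)$-algebra by means of $y$. Fix $\lambda\in\T$ which is not a root of unity. The fibre $\cD=\cC|_\lambda$ is an irrational rotation algebra with generators $b$ and $s$, so $\cD\in\cS$ and $b$ is a Haar unitary.

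Choose non-zero projections $e_1,e_2,e_3\in\cD$ with sum $1$ such that $e_1$ and $e_2$ are equivalent. The inclusions induce isomorphisms $\K_1(e_i\cD e_i)\cong\K_1(\cD)$. So we can choose Haar unitaries $u_i\in e_i\cD e_i$ whose classes in $\K_1(\cD)$ are $[s]$, $0$ and $[b]-[s]$, for $i=1,2,3$ respectively. Then
$$b'=u_1+u_2+u_3$$
is a Haar unitary with $[b']=[b]$. By Theorem~\ref{thm:Lin}(2), after conjugating all the $e_i$ and $u_i$ by one unitary, we may assume that $\|b'-b\|<\delta/2$.

\emph{Step 2: extension to an arc.} In $\cD$, the unitary $u_1+1-e_1$ is homotopic to $s$, and $u_2+1-e_2$ is homotopic to $1$. By Lemma~\ref{lem:lift} there is a closed arc $J\neq\T$, with $\lambda$ in its interior $J^\circ$, over which all these data exist. That is, in $\cC|_J$ we have projections $e_1,e_2,e_3$ with sum $1$, with $e_1,e_2$ the diagonal matrix units of a copy of $M_2$, and unitaries $u_i$ of the corners such that $b'=u_1+u_2+u_3$ satisfies
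\begin{equation}\label{eq:data}
\|b'-b\|<\delta/2,\qquad u_1+1-e_1\sim s,\qquad u_2+1-e_2\sim1 .
\end{equation}
Here $\sim$ denotes homotopy in the unitary group of $\cC|_J$.

\emph{Step 3: the unitary $w$.} The ideal $\cI=C_0(J^\circ)\cC$ of $\cC$ is mapped isomorphically onto an ideal of $\cC|_J$, and we identify the two. Choose a continuous map $\T\to\T$ of degree one which equals $1$ outside $J^\circ$. Applying it to $y$ we get a central unitary $f\in1+\cI$, which is homotopic to $y$ through central unitaries of $\cC$. Put
$$w=fe_1+f^*e_2+e_3=1+(f-1)e_1+(f^*-1)e_2\in1+\cI .$$
We regard $w$ as a unitary of $\cC$. It commutes with $b'$ over $J$ and equals $1$ outside $J$. Hence $\|[w,b]-1\|<\delta$.

Let $e(\sigma)$ be a path of projections from $e_1$ to $e_2$ in the copy of $M_2$. Then
$$\big(fe(\sigma)+1-e(\sigma)\big)\big(f^*e_2+1-e_2\big)$$
is a path of unitaries in $1+\cI$ from $w$ to $1$. Hence $[w]=0$.

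\emph{Step 4: the Bott class.} Let $v\in1+\cI$ and $u\in\cC|_J$ be unitaries. Then $\hat v$ takes values in $1+M_2(\cI)$, and so does $\omega(v,u)$. We may therefore regard $\omega(v,u)$ as a path in $U_2(\cC)$. This path depends continuously on $u$. If $u$ is the restriction of a unitary of $\cC$, it is the path formed with that unitary in $\cC$. All classes below are taken in $\K_0(\cC)$.

Join $b'$ to $b$ by a path of unitaries in $\cC|_J$ which stays within $\delta/2$ of $b'$. This gives
$$\langle\omega(w,b)\rangle=\langle\omega(w,b')\rangle .$$
Next we claim that
\begin{equation}\label{eq:split}
\omega(w,b')=\omega(f,\,u_1+1-e_1)\;\omega(f^*,\,u_2+1-e_2).
\end{equation}
Indeed, all three paths commute with the projections $e_i\oplus e_i$. In the first corner both sides are $\omega(fe_1,u_1)$, in the second both are $\omega(f^*e_2,u_2)$, and in the third both are constant.

Since $f$ is central, $\omega(f,u)$ and $\omega(f^*,u)$ are loops for every $u$. So (\ref{eq:data}) and (\ref{eq:split}) give
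$$\langle\omega(w,b')\rangle=\langle\omega(f,s)\rangle+\langle\omega(f^*,1)\rangle=\langle\omega(f,s)\rangle .$$
Finally $\langle\omega(f,s)\rangle=\langle\omega(y,s)\rangle$, because $f$ and $y$ are homotopic through central unitaries. This proves (\ref{eq:goal}).
\end{proof}

We can now glue the local solutions.

\begin{theorem}\label{thm:conj}
The unitaries $b$ and $zb$ are approximately unitarily equivalent in $C^*(E)$.
\end{theorem}

\begin{proof}
Let $0<\ep<1/2$. Let $\delta_1$ be the constant of Theorem~\ref{thm:BHL} for $\ep/2$, and let $\delta_0$ be as in Lemma~\ref{lem:compare}. Choose $\delta>0$ with $2\delta<\min\{\ep,\delta_0,\delta_1\}$. We must find an $\ep$-solution in $\cA$.

For $\lambda\in\T$ put $X_\lambda=\{x\in X:x(1)=\lambda\}$. This is a coset of the dual of $\Q/\Z$, so it is compact and totally disconnected. The central unitary $z$ makes $\cA$ a $C(\T)$-algebra, whose fibre at $\lambda$ is $\cD_\lambda:=\cA|_{X_\lambda}$.

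\emph{Step 1: every $\cD_\lambda$ contains an admissible $\delta$-solution.} By Propositions~\ref{prop:simple} and~\ref{prop:exc} and Lemma~\ref{lem:lift}, every point of $X_\lambda$ has a clopen neighbourhood in $X_\lambda$ over which there is an admissible $\delta$-solution. Refine this cover to a finite clopen partition. Then $\cD_\lambda$ is the direct sum of its restrictions to the pieces, and we take the direct sum of the solutions.

\emph{Step 2: if $\lambda\neq1$, any two admissible $\delta$-solutions $w,w'\in\cD_\lambda$ are joined by a path of $\ep$-solutions.} Let $x\in X_\lambda$. Then $x\neq x_0$, so $\cA|_x\in\cS$ and $b$ has spectrum $\T$ in $\cA|_x$. Put $v=w(x)^*w'(x)$. Then $[v]=0$. By Lemmas~\ref{lem:diff} and~\ref{lem:compare}, $\|vb-bv\|<2\delta$ and $\bott(b,v)=0$. Theorem~\ref{thm:BHL} gives a path of unitaries $v_t$ from $1$ to $v$ with $\|v_tb-bv_t\|<\ep/2$. The path $w(x)v_t$ joins $w(x)$ to $w'(x)$, and
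$$\|w(x)v_tbv_t^*w(x)^*-zb\|<\ep/2+\delta<\ep .$$
By Lemma~\ref{lem:lift} it lifts to a path of $\ep$-solutions from $w$ to $w'$ over a clopen neighbourhood of $x$ in $X_\lambda$. As in Step 1, we pass to a finite clopen partition and take the direct sum of the paths.

\emph{Step 3: gluing over the circle.} From now on restrictions refer to the $C(\T)$-algebra structure. By Step 1 and Lemma~\ref{lem:lift}, there is an admissible $\delta$-solution over a neighbourhood of each point of $\T$. By compactness we can choose points $\lambda_1,\dots,\lambda_m$ in cyclic order, with $m\geq3$ and \emph{all different from $1$}, such that each arc $J_j=[\lambda_{j-1},\lambda_j]$ has a closed neighbourhood over which there is an admissible $\delta$-solution $w_j$. Indices are taken modulo $m$.

Both $w_j$ and $w_{j+1}$ are defined near $\lambda_j$. By Step 2 and Lemma~\ref{lem:lift}, there are a short arc $I_j=[\lambda_j,\lambda_j']\subsetneq J_{j+1}$ and a path $\gamma_j$ of $\ep$-solutions in $\cA|_{I_j}$ from $w_j$ to $w_{j+1}$. Let $h_j:I_j\to[0,1]$ be a homeomorphism with $h_j(\lambda_j)=0$, regarded as a central element of $\cA|_{I_j}$. The homomorphism
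$$C([0,1])\otimes\cA|_{I_j}\to\cA|_{I_j},\qquad g\otimes a\mapsto g(h_j)a,$$
sends $\gamma_j$ to a unitary $\tilde w_j$ whose value at $\lambda\in I_j$ is $\gamma_j(h_j(\lambda))(\lambda)$. Thus $\tilde w_j$ is an $\ep$-solution which agrees with $w_j$ at $\lambda_j$ and with $w_{j+1}$ at $\lambda_j'$.

The unitaries $\tilde w_j$ on $[\lambda_j,\lambda_j']$ and $w_{j+1}$ on $[\lambda_j',\lambda_{j+1}]$ agree at all common endpoints. By the pullback property they define a unitary $w\in\cA$, and $\|wbw^*-zb\|<\ep$.
\end{proof}

\begin{corollary}\label{cor:roots}
For every $q\in\Q$, the unitaries $b^q$ and $(zb)^q=z^qb^q$ are approximately unitarily equivalent in $C^*(E)$.
\end{corollary}

\begin{proof}
For $q\neq0$, apply to Theorem~\ref{thm:conj} the automorphism of $E$ which multiplies the matrices in $V$ by $q$ and fixes each $s^a$.
\end{proof}

\section{Torsion-free groups with isomorphic $C^*$-algebras}\label{sec:groups}

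Since $z$ is central, $b$ and $zb$ induce the same inner automorphism of $E$. We first enlarge $E$ so that the two automorphisms become different. Let $E$ act on $W=\Q^2\oplus\Q^2$ by
$$M\cdot(\xi,\eta)=(\xi+M\eta,\eta),\qquad s^a\cdot(\xi,\eta)=(P_a\xi,(P_a^t)^{-1}\eta),\qquad M\in V,\ a\in\Q,$$
and put
$$B=W\rtimes E .$$
The action is faithful. In the coordinates $(\xi_1,\xi_2,\eta_2,\eta_1)$ it is given by upper unitriangular matrices. So $B$ embeds in the group of upper unitriangular $5\times5$ matrices over $\Q$. In particular $B$ is torsion-free and nilpotent of class at most $4$. The class is exactly $4$, since for $h=((0,0),(1,0))\in W$ we have
$$[s,[b,[s,h]]]=((-1,0),(0,0))\neq0 .$$
A central element of $B$ acts trivially on $W$, so it lies in $W$ and is fixed by $E$. Hence the centre is
$$Z(B)=\{((q,0),(0,0)):q\in\Q\}.$$

\begin{lemma}\label{lem:B}
{\rm(1)} Let $q\in\Q$ and $h\in B$. If $[b^q,h]\in Z(B)$, then $[b^q,h]$ is the identity.

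{\rm(2)} Every element of $Z(B)$ has the form $[zb,h]$ with $h\in W$.
\end{lemma}

\begin{proof}
(1) We may assume that $q\neq0$. Write $h=(\xi,\eta)Ms^a$. By (\ref{eq:rel}), the image of $[b^q,h]$ in $E$ is $y^{aq}z^{-a^2q/2}$. This image is trivial, so $a=0$. Then $[b^q,h]=((0,q\eta_2),(0,0))$, which lies in $Z(B)$ only if it is the identity.

(2) For $h=(\xi,\eta)$ we have $[zb,h]=((2\eta_1,\eta_2),(0,0))$. Take $\eta_2=0$.
\end{proof}

\begin{definition}\label{def:GS}
Let $\mathcal P$ be the set of primes. Put
$$L=\bigoplus_{p\in\mathcal P}\ \bigoplus_{j\geq1}B_{p,j},\qquad R=\bigoplus_{p\in\mathcal P}\Z[1/p],$$
where each $B_{p,j}$ is a copy of $B$. For $S\subset\mathcal P$ put
$$b_p=\begin{cases}zb,&p\in S,\\ b,&p\notin S.\end{cases}$$
Let $\alpha^S$ be the action of $R$ on $L$ in which $r=(r_p)$ acts on $B_{p,j}$ as $\Ad(b_p^{r_p})$. We define
$$G_S=L\rtimes_{\alpha^S}R .$$
\end{definition}

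Let $\rho(r)\in\prod_{p,j}B_{p,j}$ be the element with coordinates $b_p^{r_p}$. Then
\begin{equation}\label{eq:embed}
(l,r)\mapsto(l\rho(r),r)
\end{equation}
embeds $G_S$ in the direct product $\big(\prod_{p,j}B_{p,j}\big)\times R$. As $G_S$ contains $B$, it is a countable torsion-free nilpotent group of class $4$.

\begin{proposition}\label{prop:noniso}
A prime $p$ belongs to $S$ if and only if there is an element $g\in G_S$ such that

{\rm(i)} $g$ has a $p^n$-th root in $G_S$ for every $n\geq1$, and

{\rm(ii)} those commutators $[g,h]$, $h\in G_S$, which are central in $G_S$ generate an abelian group of infinite rank.

\noindent In particular, $G_S\cong G_{S'}$ implies $S=S'$.
\end{proposition}

\begin{proof}
Suppose that $p\in S$. Let $g$ be the element $1$ of the summand $\Z[1/p]$ of $R$. It satisfies (i). The subgroups $Z(B_{p,j})$, $j\geq1$, are central in $G_S$. By Lemma~\ref{lem:B}(2) they consist of commutators $[g,h]$. So (ii) holds.

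Suppose that $p\notin S$, and let $g=(l,r)$ satisfy (i). Then $r\in\bigcap_np^nR$, so $r_{p'}=0$ for all primes $p'\neq p$. Let $F$ be the finite set of indices at which $l$ is non-trivial. Under the embedding (\ref{eq:embed}), every coordinate of $g$ at an index outside $F$ is $b^{r_p}$ or the identity.

Let $[g,h]$ be central in $G_S$. It lies in $L$ and commutes with $L$, so each of its coordinates lies in $Z(B)$. By Lemma~\ref{lem:B}(1), its coordinates outside $F$ are trivial. Thus all such commutators lie in a subgroup isomorphic to $\Q^{|F|}$, and (ii) fails.
\end{proof}

\begin{proposition}\label{prop:iso}
For every $S\subset\mathcal P$ there is an isomorphism $C^*(G_\emptyset)\to C^*(G_S)$ which preserves the canonical traces.
\end{proposition}

\begin{proof}
All the groups involved are amenable, and
$$C^*(G_S)=C^*(L)\rtimes_{\alpha^S}R,\qquad C^*(L)=\bigotimes_{p,j}C^*(B_{p,j}).$$
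For $p\in S$ and $j\geq1$, Corollary~\ref{cor:roots} gives a unitary $w_{p,j}\in C^*(E)\subset C^*(B_{p,j})$ with
$$\|w_{p,j}\,b^{1/p^j}\,w_{p,j}^*-b_p^{1/p^j}\|<(2p)^{-j}.$$
For $p\notin S$ put $w_{p,j}=1$. Let
$$\psi=\bigotimes_{p,j}\Ad w_{p,j}.$$
This is an automorphism of $C^*(L)$ which preserves the canonical trace.

For $q\in\Z[1/p]$ put $c_{p,j}(q)=w_{p,j}b^qw_{p,j}^*\,b_p^{-q}$. For all large $j$ the number $n=p^jq$ is an integer. Taking $n$-th powers in the inequality above, we get
$$\|c_{p,j}(q)-1\|\leq|n|(2p)^{-j}=|q|\,2^{-j}.$$
An element $r\in R$ has only finitely many non-zero coordinates. Hence $\sum_{p,j}\|c_{p,j}(r_p)-1\|<\infty$, and the product
$$c(r)=\bigotimes_{p,j}c_{p,j}(r_p)$$
converges in norm to a unitary of $C^*(L)$. Checking on each tensor factor, we find
\begin{equation}\label{eq:cocycle}
c(r+r')=c(r)\,\alpha^S_r(c(r')),\qquad \psi\circ\alpha^\emptyset_r\circ\psi^{-1}=\Ad c(r)\circ\alpha^S_r .
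\end{equation}

Let $U_r$ and $U_r'$ be the canonical unitaries of $C^*(L)\rtimes_{\alpha^\emptyset}R$ and $C^*(L)\rtimes_{\alpha^S}R$. By (\ref{eq:cocycle}), the formulas
$$\Psi(a)=\psi(a),\qquad\Psi(U_r)=c(r)U_r',\qquad a\in C^*(L),\ r\in R,$$
define a homomorphism $\Psi:C^*(G_\emptyset)\to C^*(G_S)$. Its inverse is given by $a\mapsto\psi^{-1}(a)$ and $U'_r\mapsto\psi^{-1}(c(r))^*U_r$. The canonical trace of $\Psi(aU_r)=\psi(a)c(r)U_r'$ is zero for $r\neq0$, and equals that of $a$ for $r=0$. So $\Psi$ preserves the canonical traces.
\end{proof}

Propositions~\ref{prop:noniso} and~\ref{prop:iso} together give our main result.

\begin{theorem}\label{thm:main}
The groups $G_S$, $S\subset\mathcal P$, are countable, torsion-free, nilpotent of class $4$, and pairwise non-isomorphic. Their $C^*$-algebras $C^*(G_S)=C^*_r(G_S)$ are all isomorphic, by isomorphisms preserving the canonical traces. In particular, none of these groups is $C^*$-superrigid.
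\end{theorem}

The same failure occurs among groups whose reduced $C^*$-algebra is simple.

\begin{corollary}
The torsion-free groups $G_S*\Z$, $S\subset\mathcal P$, are pairwise non-isomorphic. Their full $C^*$-algebras are all isomorphic, and their reduced $C^*$-algebras are simple and all isomorphic.
\end{corollary}

\begin{proof}
The group $G_S$ has non-trivial centre, so it is freely indecomposable, and it is not cyclic. By the Kurosh subgroup theorem, $G_S*\Z$ determines $G_S$. The algebra $C^*(G_S*\Z)$ is the full unital free product of $C^*(G_S)$ and $C(\T)$. The algebra $C^*_r(G_S*\Z)$ is their reduced free product with respect to the canonical traces. By Theorem~\ref{thm:main}, neither depends on $S$ up to isomorphism. Simplicity follows from \cite{PS}.
\end{proof}

\begin{remark}
The proof of Proposition~\ref{prop:iso} needs infinitely many tensor factors, and the proof of Theorem~\ref{thm:conj} uses the divisibility of the centre of $E$. Our arguments therefore say nothing about finitely generated groups. They also leave open the case of nilpotent groups of class $3$, and that of groups of class $2$ not covered by Theorem~\ref{thm:ER}.
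\end{remark}

\section*{Appendix}

In this section we compare the class $\langle\omega(v,u)\rangle$ with the Bott element of Exel and Loring. We use two properties of the latter. It is natural for unital homomorphisms. For the coordinate functions $\fu,\fv$ of $\T^2$, the element $\bott(\fu,\fv)$ generates the subgroup of classes of rank zero in $\K_0(C(\T^2))$.

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
The loop $\omega(\fv,\fu)$ is constant at the point $(1,1)\in\T^2$, so its class has rank zero. Hence there is an integer $m$ with $\langle\omega(\fv,\fu)\rangle=m\bott(\fu,\fv)$. By naturality, the identity
\begin{equation*}
\langle\omega(v,u)\rangle=m\bott(u,v)\tag{$*$}
\end{equation*}
holds for every pair of commuting unitaries in a unital $C^*$-algebra.

We claim that $(*)$ holds whenever $\|uv-vu\|$ is smaller than some universal $\delta_0>0$. Otherwise there are unitaries $u_n,v_n$ in unital $C^*$-algebras $\cD_n$ for which $(*)$ fails and $\|u_nv_n-v_nu_n\|\to0$. After discarding finitely many terms, both sides of $(*)$ are defined for the unitaries $(u_n)_n$ and $(v_n)_n$ of $\prod_n\cD_n$. Let $\Delta\in\K_0(\prod_n\cD_n)$ be the difference of the two sides. The two unitaries commute modulo $\bigoplus_n\cD_n$, so $\Delta$ vanishes in the $\K_0$-group of the quotient. By exactness it comes from $\K_0(\bigoplus_n\cD_n)=\bigoplus_n\K_0(\cD_n)$. Hence its image in $\K_0(\cD_n)$ is zero for large $n$, a contradiction.

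It remains to show that $m=\pm1$. For large $n$, take the clock and shift matrices $u,v\in M_n(\C)$, with $[v,u]=e^{2\pi i/n}$. The path $\omega(v,u)$ has determinant $1$ throughout. So the loop which defines $\langle\omega(v,u)\rangle$ has determinant $e^{-2\pi it}$, and its class generates $\K_0(M_n(\C))=\Z$. By $(*)$ this generator is divisible by $m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BEEK} O. Bratteli, G. A. Elliott, D. E. Evans and A. Kishimoto, \emph{Homotopy of a pair of approximately commuting unitaries in a simple $C^*$-algebra}, J. Funct. Anal. 160 (1998), 466--523.

\bibitem{CH} S. Chakraborty and J. Hua, \emph{Higher dimensional Bott classes and the stability of rotation relations}, arXiv:2109.00739.

\bibitem{CI} I. Chifan and A. Ioana, \emph{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. 329 (2018), 819--850.

\bibitem{Dadarlat} M. Dadarlat, \emph{Continuous fields of $C^*$-algebras over finite dimensional spaces}, Adv. Math. 222 (2009), 1850--1881.

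\bibitem{EGM} C. Eckhardt, E. Gillaspy and P. McKenney, \emph{Finite decomposition rank for virtually nilpotent groups}, Trans. Amer. Math. Soc. 371 (2019), 3971--3994.

\bibitem{ER} C. Eckhardt and S. Raum, \emph{$C^*$-superrigidity of $2$-step nilpotent groups}, Adv. Math. 338 (2018), 175--195.

\bibitem{EE} G. A. Elliott and D. E. Evans, \emph{The structure of the irrational rotation $C^*$-algebra}, Ann. of Math. 138 (1993), 477--501.

\bibitem{EL} R. Exel and T. A. Loring, \emph{Invariants of almost commuting unitaries}, J. Funct. Anal. 95 (1991), 364--376.

\bibitem{HL} J. Hua and H. Lin, \emph{Rotation algebras and the Exel trace formula}, Canad. J. Math. 67 (2015), 404--423.

\bibitem{HW} J. Hua and Q. Wang, \emph{Stability of rotation relations in $C^*$-algebras}, Canad. J. Math. 73 (2021), 1171--1203.

\bibitem{KW} E. Kirchberg and W. Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. 15 (2004), 63--85.

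\bibitem{Lin-book} H. Lin, \emph{An introduction to the classification of amenable $C^*$-algebras}, World Scientific, 2001.

\bibitem{Lin07} H. Lin, \emph{Classification of homomorphisms and dynamical systems}, Trans. Amer. Math. Soc. 359 (2007), 859--895.

\bibitem{Lin09} H. Lin, \emph{The range of approximate unitary equivalence classes of homomorphisms from AH-algebras}, Math. Z. 263 (2009), 903--922.

\bibitem{Lin10} H. Lin, \emph{Approximate homotopy of homomorphisms from $C(X)$ into a simple $C^*$-algebra}, Mem. Amer. Math. Soc. 205 (2010), no.~963.

\bibitem{Omland} T. Omland, \emph{Free nilpotent groups are $C^*$-superrigid}, Proc. Amer. Math. Soc. 148 (2020), 283--287.

\bibitem{PR} J. A. Packer and I. Raeburn, \emph{On the structure of twisted group $C^*$-algebras}, Trans. Amer. Math. Soc. 334 (1992), 685--718.

\bibitem{PS} W. L. Paschke and N. Salinas, \emph{$C^*$-algebras associated with free products of groups}, Pacific J. Math. 82 (1979), 211--221.

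\bibitem{Rieffel} M. A. Rieffel, \emph{$C^*$-algebras associated with irrational rotations}, Pacific J. Math. 93 (1981), 415--429.

\bibitem{Rordam} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004), 1065--1084.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{Scheinberg} S. Scheinberg, \emph{Homeomorphism and isomorphism of abelian groups}, Canad. J. Math. 26 (1974), 1515--1519.

\bibitem{W07} W. Winter, \emph{Simple $C^*$-algebras with locally finite decomposition rank}, J. Funct. Anal. 243 (2007), 394--425.

\bibitem{W10} W. Winter, \emph{Decomposition rank and $\mathcal Z$-stability}, Invent. Math. 179 (2010), 229--301.

\end{thebibliography}

\end{document}
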